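# Density of hyperbolicity for smooth quasiperiodically forced circle diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every irrational frequency and every $1\le r\le\infty$, an open and dense set of $C^r$ quasiperiodically forced circle diffeomorphisms is hyperbolic: there are finitely many attracting and repelling curves, and every other orbit goes from the latter to the former. In particular, mode-locking is $C^r$ open and dense. This answers a question of Wang and Zhang that was open even for $r=1$. For the forced Arnold map it suffices to perturb the forcing function.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$ and fix an irrational $\omega$. Let $\mathcal F^r$ be the space of $C^r$ functions $F_\theta(x)$ on $\mathbb T\times\mathbb R$ with $\partial_xF>0$ and $F_\theta(x+1)=F_\theta(x)+1$. These are the lifts of the quasiperiodically forced circle diffeomorphisms
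$$(\theta,x)\mapsto(\theta+\omega,F_\theta(x))$$
of $\mathbb T^2$ that are homotopic to the identity. Write $F^n_\theta$ for the fibre maps of the iterates. The rotation number $\rho(F)=\lim (F^n_\theta(x)-x)/n$ exists and is independent of $(\theta,x)$ [H]. The map is *mode-locked* if $\tau\mapsto\rho(F+\tau)$ is constant near $0$.

Bjerklöv and Jäger [BJ] proved that mode-locking is always caused by a trapping annulus, in analogy with unforced circle maps. Without forcing, Morse–Smale diffeomorphisms are moreover open and dense. We prove that this also survives quasiperiodic forcing.

Call $F$ *hyperbolic* if there are disjoint nonempty invariant sets $\mathcal A,\mathcal R\subset\mathbb T^2$, each a finite union of disjoint closed $C^1$ curves transverse to the fibres, such that:

- for some $n\geq1$, $\partial_xF^n<1$ on $\mathcal A$ and $\partial_xF^{-n}<1$ on $\mathcal R$;
- every other orbit tends to $\mathcal A$ in the future and to $\mathcal R$ in the past.

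**Theorem 1.** *For every irrational $\omega$ and every $r\in\{1,2,\dots,\infty\}$, the hyperbolic maps are open and dense in $\mathcal F^r$. Consequently mode-locking is open and dense. For generic $F$, the function $\tau\mapsto\rho(F+\tau)$ is a devil's staircase, that is, it is locally constant on an open dense set.*

**Theorem 2.** *For the same $\omega,r$ and every $0<\alpha<1$, the map $x+\frac{\alpha}{2\pi}\sin2\pi x+g(\theta)$ is hyperbolic for an open dense set of $g\in C^r(\mathbb T)$. For generic $g$, the Arnold tongues of $x+\tau+\frac{\alpha}{2\pi}\sin2\pi x+\lambda g(\theta)$ are dense in the space of parameters $(\tau,\alpha,\lambda)$.*

Strange nonchaotic attractors occur for parameter sets of positive measure in open sets of families [J]. By Theorem 1, they never persist on an open set of maps.

### Previous results

Density of mode-locking in the $C^0$ topology was proved by Wang, Zhou and Jäger [WZJ] for generic $\omega$, and by Zhang [Z] for all irrational $\omega$. The best previous global result is that of Wang and Zhang [WZ]. It treats maps that are smooth in $x$ but only continuous in $\theta$, including Arnold maps with $C^0$-generic forcing. They ask whether a $C^1$-generic map is mode-locked [WZ, Question 1.3], and raise the same question for $C^r$.

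With smooth dependence on $\theta$, mode-locking was known to be locally dense for analytic flows near rotations [KWYZ]. Certain strongly contracting families were known to have infinitely many plateaus [WJ].

Our proof also applies to linear cocycles.

**Theorem 3.** *For the same $\omega,r$, uniform hyperbolicity is dense among the $C^r$ cocycles $\mathbb T\to SL(2,\mathbb R)$ homotopic to a constant. The Schrödinger operator with potential $V(\theta+n\omega)$ has Cantor spectrum for generic $V\in C^r(\mathbb T)$.*

Much more was known in the linear case. The $C^0$ statement is in [ABD]. Cantor spectrum is known for large cosine-like potentials at Diophantine frequency [S, YWZ], and for analytic potentials in the regime of positive Lyapunov exponent [GS, GJY, HSY]. Our main contribution is the nonlinear case, where there is no spectral theory. We make no claim about the analytic topology or about a prescribed forcing function.

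### Method

Section 3 shows that nonuniform hyperbolicity is dense. It uses Arnold's complex rotation number construction (see [BG]) as a substitute for the complexified Lyapunov exponent, an inequality in the spirit of Kotani [K], and Avila's half-disc argument [A].

Sections 4–6 show that, after a perturbation, uniform hyperbolicity of a return map fails only at finitely many transverse crossings. Their signs add up to zero. The estimates are of Wegner and Kac–Rice type. Random variations of the potential were used in the linear case by Chan [C], and the use of critical intervals follows [Y, J].

Section 7 moves the crossings and cancels them in pairs. The model is the opening of a spectral gap at a resonance between opposite slopes [S, GS, YWZ].

## 2. Preliminaries

Fix an integer $r\ge2$. Until Section 8 all maps are smooth. They satisfy a fixed bound on $\|G-x\|_{C^2}+\|1/\partial_xG\|_\infty$, except that Sections 3.1–3.2 use no bounds on $\theta$-derivatives. "Close" refers to the $C^1$ norm. A *forcing perturbation* adds a function of $\theta$. Constants $c,C>0$ do not depend on the scales introduced below.

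### 2.1 Weights and shadowing

The *weights* of an orbit $z_j=G^j_\theta(z_0)$ are $p_j=1/\partial_xG^j_\theta(z_0)$. Thus $p_i/p_j$ is the derivative from time $i$ to time $j$, and
$$\partial_\theta z_n=\frac S{p_n},\qquad S=\sum_{j=1}^np_j\,\partial_\theta G(\theta+(j-1)\omega,z_{j-1}).\tag{1}$$
In the family $G+\tau$ we have $\partial_\tau z_j=\sum_{i=1}^jp_i/p_j$. Since $z_j-z_0=O(j)$,
$$\int_{-1}^1\frac{p_i}{p_j}\,d\tau\le Cj\qquad(0\le i\le j,\ j\ge1).\tag{2}$$

A forward orbit is *$K$-stable* on a time interval if $p_i/p_j\le K$ for all $i\le j$ in that interval. For a backward orbit we require $p_j/p_i\le K$. All statements about forward orbits have backward versions.

**Lemma 2.1.** *Let an orbit be $K$-stable on $[0,n]$. Change its initial point and each of the $n$ fibre maps by at most $\eta\le c/(n^2K)$. Then the orbit moves by at most $4nK\eta$, and the ratios of weights change by factors $\exp O(n^2K\eta)$.*

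*Proof.* The displacements satisfy $d_j=(p_{j-1}/p_j)e^{O(|d_{j-1}|)}d_{j-1}+\eta_j$, with $|\eta_j|\le\eta$. While $\sum_{i<j}|d_i|\le4n^2K\eta$, this gives $|d_j|\le2(j+1)K\eta$. Induction proves the first claim. Summing the changes of the logarithmic derivatives proves the second. ∎

### 2.2 Random forcing

Fix a smooth $\chi\ge0$ supported in $[-1,1]$ with $\sum_{\nu\in\mathbb Z}\chi(\cdot-\nu)=1$. Let $1/h$ be a large integer. *Random forcing of mesh $h$ and amplitude $s$* is
$$\psi(\theta)=\sum_\nu\xi_\nu\,\chi(\theta/h-\nu),$$
where the $\xi_\nu$, indexed modulo $1/h$, are independent and uniform in $[-s,s]$.

We have $\|\psi\|_{C^r}\le Csh^{-r}$. Values at $2h$-separated points are independent. Each value involves some $\xi_\nu$ with coefficient at least $1/2$, so it has density at most $1/s$.

### 2.3 Letters and words

Let $q^-<q$ be consecutive continued fraction denominators of $\omega$. A *$q$-base* is a half-open interval $J$ of length $\|q^-\omega\|\in(1/2q,1/q)$. Its *floors* $J+j\omega$, $0\le j<q$, are disjoint. The points $j\omega$ lie within $1/q$ of distinct multiples of $1/q$, so an interval of length $\delta$ contains at least $\delta q-4$ floors.

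The first return map to $J$ exchanges two intervals, the *columns*. Their return times are $q$ and $q+q^-$, and their images before return partition $\mathbb T$.

A *letter* is a map $G^n_\theta$, where $\theta$ lies in the closure of a column and $n$ is the return time of that column. A *word* is a composition of consecutive letters. Its *length* is its total number of iterates. Its *cut times* are the times at which its letters begin or end.

A *partition of order $d$* divides the fibre circle into $2d$ closed arcs, belonging alternately to sets $A$ and $R$. Their lifts, in increasing order, are $\dots,A_i,R_i,A_{i+1},\dots$, with midpoints $a_i\in A_i$ and $b_i\in R_i$. A word $W$ is:

- *trapping* if $W(A)\cap R=\emptyset$ on the circle;
- *good* if it is trapping, $W'\le1/2$ on $A$, and $(W^{-1})'\le1/2$ on $R$.

**Lemma 2.2.** *If all letters are trapping and all sufficiently long words are good, then $G$ is hyperbolic. Hyperbolicity is $C^1$ open and implies mode-locking.*

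*Proof.* Let $\mathcal A$ be the union of the full orbits that can be divided into letters with all cut points in $A$. Define $\mathcal R$ likewise. These sets are compact, nonempty and invariant. The first is uniformly contracting and the second uniformly expanding. By trapping, every other orbit goes from $\mathcal R$ to $\mathcal A$.

For some $\delta>0$, fibre arcs of length at most $\delta$ that meet $\mathcal A$ shrink uniformly under iteration. Covering fibres in the distant past by such arcs shows that each fibre of $\mathcal A$ has at most $1+1/\delta$ points. Take a fibre of maximal cardinality. Its distant backward images are $\delta$-separated. By minimality of the rotation and compactness, every fibre has that cardinality and is $\delta$-separated. Hence $\mathcal A$ is a finite union of continuous closed curves. They are $C^1$ by the graph transform, since the series (1) converges geometrically. The same applies to $\mathcal R$.

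Small trapping neighbourhoods of $\mathcal A$ and $\mathcal R$ for an iterate and its inverse persist under $C^1$ perturbation. So do the derivative bounds on them and the bounded transit time between them. The preceding paragraph then gives openness. A trapping annulus around an attracting curve keeps the rotation number constant. ∎

### 2.4 Buffers

Below, $q$ runs through an infinite set of denominators. We freely pass to subsequences and take $q$ large. A positive quantity is *polynomial* if it lies between $q^{-\gamma}$ and $q^\gamma$ for some fixed $\gamma$. It is *negligible* if it is $O(q^{-\gamma})$ for every $\gamma$.

We say that $F$ *has buffers of order $d$* if there is a partition of order $d$ with the following property. For infinitely many $q$ there are a $q$-base $J$, a map $G$, a polynomial *radius* $\varrho\le1/q$ and a negligible $\varepsilon$ such that:

- $G\to F$ in $C^r$;
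- for every $\tilde G$ that is $\varrho$-close to $G$ and every $\theta\in\bar J$, there are $1\le m_\pm\le q/2$ with
$$\partial_x\tilde G_\theta^{m_+}\le\varepsilon\ \text{ on }A,\qquad \partial_x\tilde G_\theta^{-m_-}\le\varepsilon\ \text{ on }R.\tag{3}$$

**Proposition A.** *If some $F_\theta$ is not a translation, then arbitrarily $C^r$-small forcing perturbations of $F$ have buffers.*

**Proposition B.** *If $F$ has buffers of order $d\ge2$, then it has buffers of order $d-1$ or is a $C^r$ limit of hyperbolic maps.*

**Proposition C.** *If $F$ has buffers of order $1$, then it is a $C^r$ limit of hyperbolic maps.*

## 3. Proof of Proposition A

For a lift $g$ of a circle diffeomorphism, put
$$Z(g)=\int_0^1\min(1,g'),\qquad H(g)=\int_0^1\sqrt{g'}.$$
Then $Z(g^{-1})=Z(g)$. Also $H(g)\le1$, with equality only for translations.

### 3.1 A pluriharmonic function

Fix $\theta$ and $n$, and write $F_j=F_{\theta+(j-1)\omega}$. Take copies $\mathcal C_0,\dots,\mathcal C_n$ of the cylinder $\mathbb T\times[0,1]$. Glue the top of $\mathcal C_{j-1}$ to the bottom of $\mathcal C_j$ by $F_j$. Glue the top of $\mathcal C_n$ to the bottom of $\mathcal C_0$ by the identity.

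Let $z_0=i$ and let $z_1,\dots,z_n$ lie in the upper half-plane. Give $\mathcal C_j$ the complex coordinate $z_jy-x$. We obtain a complex torus $\mathbb C/(\mathbb Z+\Omega\mathbb Z)$ whose horizontal cycle has period $\pm1$.

Relative to $z=(i,\dots,i)$, the Beltrami coefficient on $\mathcal C_j$ is $(1+iz_j)/(1-iz_j)$. Normalized solutions of the Beltrami equation depend holomorphically on the coefficient [AB]. Hence $M_\theta(z)=\operatorname{Im}\Omega>0$ is pluriharmonic.

This number is also the least Dirichlet energy of a closed real 1-form with horizontal period 1. That is,
$$M_\theta(z)=\min\sum_{j=0}^n e_j,\qquad e_j=\int_{\mathcal C_j}\left(\operatorname{Im}z_j\,(\partial_xu_j)^2+\frac{(\partial_yu_j+\operatorname{Re}z_j\,\partial_xu_j)^2}{\operatorname{Im}z_j}\right).\tag{4}$$
Here $u_j\in H^1_{loc}$, $u_j(x+1,y)=u_j(x,y)+1$, and the traces match up to additive constants.

**Lemma 3.1.** *For $t\in\mathbb R^n$ let $g_t=(F_n+t_n)\circ\dots\circ(F_1+t_1)$. Then*
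$$\limsup_{z\to t}M_\theta(z)\le2+2\log(1/Z(g_t)).$$
*Moreover, $M_\theta(z)\le Cn$ when all $|z_j|\le1$.*

*Proof.* Put $g=g_{\operatorname{Re}z}$ and $Z=Z(g)\ge e^{-Cn}$. Define $v$ by $v'=\min(1,g')/Z$. Both $v$ and $v\circ g^{-1}$ are increasing, of degree one, and $1/Z$-Lipschitz.

Place $v$ on the top of $\mathcal C_0$. Transport it through $\mathcal C_1,\dots,\mathcal C_n$, keeping it constant in the directions $(\operatorname{Re}z_j,1)$. This costs at most $e^{Cn}\sum_{j\ge1}\operatorname{Im}z_j$ and ends with $v\circ g^{-1}$.

To fill $\mathcal C_0$, use $V(x,y)=\frac1{2y}\int_{x-y}^{x+y}v$ for $0<y\le1/2$. We have
$$|V_y|\le V_x\le\min(1/Z,1/2y),\qquad \int_0^1 V_x\,dx=1.$$
So its energy is at most $1+\log(1/Z)$. Since $V(x,1/2)=x+\text{const}$, it can be glued to the corresponding extension of $v\circ g^{-1}$. This proves the first claim.

In a cylinder with $\operatorname{Im}z_j>1$, we can instead use such extensions in two collars of conformal height $1/2$, with a linear function between them. Thus, for fixed $n$, the function $M_\theta(z)-\sum\operatorname{Im}z_j$ is bounded above. Its upper limits at real points are at most $Cn$. The maximum principle on the half-plane $\zeta\mapsto\operatorname{Re}z+\zeta\operatorname{Im}z$ gives the second claim. ∎

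### 3.2 Exponential singularity

**Lemma 3.2.** *Suppose some $F_\theta$ is not a translation, and let $0<\kappa<1/2$. There is a smooth $\psi$ with $|\psi|\le1$, and there are arbitrarily small real $\lambda$, such that $G=F+\kappa(t+\lambda(1-t^2)\psi)$ satisfies*
$$\limsup_{n\to\infty}\frac1n\int\log\frac1{Z(G^n_\theta)}\,d\theta>0\tag{5}$$
*for a set of $t\in(-1,1)$ of positive measure.*

*Proof.* **Step 1: analyticity in $\lambda$.** For any smooth $\psi$ with $|\psi|\le1$, set
$$z_j=\kappa\big(\zeta+\lambda(1-\zeta^2)\psi(\theta+(j-1)\omega)\big),\qquad m_n(\zeta,\lambda)=\frac1n\int M_\theta(z)\,d\theta .$$
Let $|\lambda|<1/3$. For real $\lambda$, we have $\operatorname{Im}z_j>0$ when $\zeta$ lies in the upper unit half-disc. For complex $\lambda$, this still holds at $\zeta=i/2$ and on the open semicircle, where $|1-\zeta^2|=2\operatorname{Im}\zeta$. In all these cases $0\le m_n\le C$, with $C$ independent of $\psi$.

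Let $\mu$ be harmonic measure for the half-disc at $i/2$. The functions
$$\Phi_n(\lambda)=m_n(i/2,\lambda)-\int_{\text{semicircle}}m_n(\zeta,\lambda)\,d\mu(\zeta)$$
are harmonic and uniformly bounded. Let $\Phi$ be a subsequential limit.

For real $\lambda$, $\Phi_n(\lambda)$ is the $\mu$-integral over $(-1,1)$ of the boundary values of $m_n$. In particular $\Phi(\lambda)\ge0$. If $\Phi(\lambda)>0$, then Lemma 3.1 and the reverse Fatou lemma give (5) on a set of positive measure. Since $\Phi$ is real analytic, it suffices to find $\psi$ with $\Phi(1/4)>0$.

**Step 2: a consequence of $\Phi(1/4)=0$.** Put $\hat G=F+\kappa\psi/4$. We show that if $\Phi(1/4)=0$, then
$$\int H(\hat G^k_\theta)\,d\theta\ge c\kappa\quad\text{for every }k,\tag{6}$$
with $c$ independent of $\psi$.

By Harnack's inequality, the contribution of the diameter to $m_n(i\eta,1/4)$ tends to zero along the subsequence. The semicircle contributes at most $C\eta$. So for every small $\eta>0$ there are arbitrarily large $n$ with $m_n(i\eta,1/4)\le C\eta$. Here $\operatorname{Im}z_j=\kappa\eta$.

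Apply Markov's inequality, in $(\theta,j)$, to the minimizers in (4). For a set of phases $\theta+j\omega$ of measure at least $1/2$, we get a chain of $k+1$ cylinders with
$$e_j,\ e_{j+k}\le C\eta,\qquad e_j+\dots+e_{j+k}\le C(k+1)\eta.$$
Let $\eta\to0$ along a sequence. The phases lying in infinitely many of these sets form a set of measure at least $1/2$.

For such a phase $\theta$, the corresponding functions are bounded in $H^1$ modulo constants. By (4), a weak limit is constant along the lines of transport. Its traces on the first and last cylinders give degree-one functions $v,v_1$ with
$$v=v_1\circ g,\qquad g=\hat G^k_\theta,\qquad \int v'^2\le C/\kappa,\qquad\int v_1'^2\le C/\kappa .$$
Hölder's inequality gives
$$1\le\int|v'|\le\Big(\int v'^2\Big)^{1/4}\Big(\int(v_1'\circ g)^2g'\Big)^{1/4}H(g)^{1/2}.$$
This proves (6).

**Step 3: choice of $\psi$.** Take random forcing of amplitude 1, with mesh so small that its values along any $k$ consecutive points of an orbit are independent. Let $U_j\varphi=\sqrt{F_j'}\,\varphi\circ F_j$, a unitary operator on $L^2(\mathbb T)$. Let $T_j$ be the expectation of translation by $\kappa\psi(\theta+(j-1)\omega)/4$. Then
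$$\mathbb E\,H(\hat G^k_\theta)=\langle U_1T_1\cdots U_kT_k1,1\rangle .$$
Each $T_j$ is a Fourier multiplier that fixes the constants. Its norm on their orthogonal complement is at most $1-c(\kappa)$.

On some interval of phases, $\langle U_j1,1\rangle=H(F_j)\le1-c$. For these $j$, the norm $\|T_{j-1}U_jT_j\|$ is uniformly smaller than 1. Indeed, if a unit vector $\varphi$ almost kept its norm, both $T_j\varphi$ and $U_jT_j\varphi$ would be almost constant.

The rotation visits this interval with bounded gaps. Hence $\mathbb E\,H(\hat G^k_\theta)\to0$ uniformly in $\theta$ as $k\to\infty$. For large $k$, some realization $\psi$ violates (6). ∎

### 3.3 Attractors and repellers

The atomicity argument below is in the style of [RW].

**Lemma 3.3.** *If $G$ satisfies (5), then for almost every $\theta$ there is a partition such that $\sup_A\partial_xG^n_\theta$ and $\sup_R\partial_xG^{-n}_\theta$ decay exponentially.*

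*Proof.* Since $Z(G^n_\theta)\ge e^{-Cn}$, there is $c>0$ such that, for infinitely many $n$, the set $\{\theta:Z(G^n_\theta)\le e^{-4cn}\}$ has measure at least $c$. On this set, $\partial_xG^n_\theta\le e^{-2cn}$ outside a set of $x$ of measure at most $e^{-2cn}$. So for a set of $\theta$ of positive measure, almost every $x$ has lower Lyapunov exponent at most $-2c$.

Let $\mathcal M$ be the set of ergodic measures with fibre exponent less than $-c$. Put
$$P=\{(\theta,x):\partial_xG_\theta^j(x)\le e^{-cj/2}\text{ for all }j\ge0\}.$$
The maximal ergodic theorem gives $\mu(P)\ge c_1>0$ for all $\mu\in\mathcal M$. By bounded distortion there is $\delta>0$ such that the fibrewise $\delta$-neighbourhood of any point of $P$ is contracted exponentially.

For $\mu,\mu'\in\mathcal M$, the measure $\int\mu_\theta\otimes\mu'_\theta\,d\theta$ is invariant. By Poincaré recurrence it gives no mass to distinct forward asymptotic pairs. Thus, for $\mu$-almost every point of $P$, its punctured $\delta$-neighbourhood has zero $\mu'_\theta$-measure.

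Taking $\mu'=\mu$ shows that $\mu_\theta$ has atoms. By ergodicity it is uniform on a finite set. Distinct atoms in $P$, of the same or different measures, are almost surely $\delta$-separated. Each measure has on average at least $c_1$ such atoms per fibre. Hence $\#\mathcal M\le1/(c_1\delta)$. Call the atoms of these measures *attractors*.

The basin of a lifted attractor is the set of points of its fibre that are forward asymptotic to it. Attractors visit $P$ infinitely often. Hence the basins are disjoint open intervals, and derivatives decay exponentially and uniformly on their compact subsets.

We claim that, for almost every $\theta$, each $x$ with lower exponent at most $-2c$ lies in a basin. Some limit $\nu$ of its empirical measures gives positive weight to some $\mu\in\mathcal M$. By Lusin's theorem we may fix in advance a compact set $\Theta$ of positive measure and a continuous graph over $\Theta$ consisting of atoms of $\mu$ in $P$. This graph has positive $\nu$-measure. Extend it continuously over an open $\Theta'\supset\Theta$, taken from a fixed countable family, with $|\Theta'\setminus\Theta|$ smaller than that measure. The orbit visits the $\delta$-neighbourhood of the extended graph with upper frequency greater than $|\Theta'\setminus\Theta|$. For Birkhoff-typical $\theta$, it therefore does so over $\Theta$. This proves the claim.

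So the basins have full measure for a positive measure set of $\theta$, and by invariance for almost every $\theta$. Their complement in the circle then has exactly as many points as there are attractors.

The same reasoning applies to the inverse, because $Z(g^{-1})=Z(g)$, and defines *repellers*. A repeller has positive exponent, so it lies in no forward basin. Symmetrically, an attractor lies in no backward basin. Counting shows that the complement of the forward basins is exactly the set of repellers, and conversely. So attractors and repellers alternate. Cutting the circle once between each two neighbours gives the partition. ∎

*Proof of Proposition A.* In Lemma 3.2, take $\kappa$ small and then $\lambda$ small. The family is strictly increasing in $t$, so (2) holds with $t$ in place of $\tau$. It follows that $\sum_j\sum_{i\le j}j^{-4}p_i/p_j<\infty$ for almost every $(t,\theta,x)$, and likewise backwards.

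Choose $t,\theta_0$ so that this holds for almost every $x$ and Lemma 3.3 applies. The iterates have bounded distortion on each arc of $A$. Hence all forward orbits from $A$ are $Cm^4$-stable on $[0,m]$. The same holds for backward orbits from $R$.

Take $m=\lfloor q^{1/7}\rfloor$, $\varrho=1/q$, and a $q$-base containing $\theta_0$. Lemma 2.1 gives (3) with $m_\pm=m$ and $\varepsilon=Ce^{-cm}$. ∎

## 4. Two perturbation lemmas

To pass from one scale to the next, we fix a constant $\gamma\ge10$ and put
$$Q=\text{the first denominator}\ge q^{100\gamma},\qquad m=Qq^{-3\gamma},\qquad \ell=Qq^{-9\gamma},\qquad\beta=\|Q^-\omega\|.\tag{7}$$
Then $Q^-<q^{100\gamma}$ and $\ell/q\ge Q^{9/10}$. We use no upper bound on $Q$, which is why $\omega$ needs no arithmetic condition.

### 4.1 Most letters are good

**Lemma 4.1.** *Let $G,J$ be as in the definition of buffers, and let $\delta\le\varrho/2$ be polynomial. Let $\gamma$ be sufficiently large and $w=q^{-120\gamma}$. There are $|\tau|\le\delta$ and a union $\mathcal B$ of at most $q^\gamma$ intervals of length $w$ such that:*

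*(a) for every map $w$-close to $G+\tau$, all letters starting outside $\mathcal B$ are good;*

*(b) every interval of length $q^{-\gamma}$ contains in its interior a $Q$-base $J'$ with $(\bar J'+j\omega)\cap\mathcal B=\emptyset$ for $|j|\le m$;*

*(c) along any base orbit of length $2Q$, the visits to $\mathcal B$ lie in at most $5q^\gamma$ time intervals of length at most $\ell/2$.*

*Proof.* Put $K=c/(q^2w)$. Cover $\bar J$ by at most $1/w$ intervals of length $w$. Call one exceptional if, at its centre, a forward orbit of some $a_i$ or a backward orbit of some $b_i$ fails to be $K$-stable for time $2q$. By (2), this happens for a set of $\tau$ of measure at most $Cq^3/K$. So for some $|\tau|\le\delta$, at most $Cq^5/\delta$ intervals are exceptional. Let $\mathcal B$ cover the starting points of the letters that start or end in one of them.

For any other letter $W$, of length $n$, Lemma 2.1 shows that the orbits of the $a_i$ are $2K$-stable. By (3) and Lemma 2.1, all orbits from $A$ are then $4K$-stable on $[m_+,n]$. Thus $W'\le4K\varepsilon\le1/2$ on $A$. None of these orbits ends in $R$, since its last $m_-$ steps would expand by at least $1/\varepsilon$. The bound on $(W^{-1})'$ is symmetric. This proves (a).

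For (b), group the times $j$ by residue modulo $Q^-$. Consecutive points in a group differ by $\beta$. The excluded left endpoints of $J'$ therefore have measure at most
$$q^\gamma\big(Q^-w+(2m+1)\beta\big)\le4q^{-2\gamma}.$$

For (c), let $0<j\le Q/2$ and $\|j\omega\|\le w$. If $Q^-\nmid j$, then $\|j\omega\|\ge(1-j\beta)/Q^->w$, a contradiction. Hence $Q^-\mid j$, and $j\le wQ^-/\beta\le\ell/2$. Now divide the orbit into five pieces of length at most $Q/2$. ∎

### 4.2 Critical letters can be made regular

A letter $G^n_\theta$ is *$\eta$-critical* if $(G+\tau)^n_\theta(a_i)=b_j$ for some $i,j$ and some $|\tau|\le\eta$.

Given $1\le k\le n$, let $X_i$ be the position at time $k$ of the orbit starting at $a_i$. Let $Y_j$ be the position at time $k$ of the orbit ending at $b_j$. The letter is *$K$-regular* if $\theta$ is at distance at least $1/K$ from the ends of its column and, for some $k$:

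- the forward orbits of all $a_i$ are $K$-stable on $[0,k]$;
- the backward orbits of all $b_j$ are $K$-stable on $[k,n]$;
- some difference $\Delta=X_i-Y_j$ satisfies $|\Delta|\le K^{-8}$ and $|\partial_\theta\Delta|\ge1/K$.

For $K\ge q^{10}$, Lemma 2.1 and (1) give the following persistence property.

> **(P)** If $\theta$ and the map change by $\eta=O(K^{-4})$, then stability holds with constant $2K$, the points $X_i,Y_j$ move by $O(qK\eta)$, and $\partial_\theta\Delta$ changes by $O(q^3K^2\eta)=o(1/K)$.

**Lemma 4.2.** *Given $G$, a $q$-base, a partition and a polynomial $\varrho\le1/q$, there are a polynomial $K\ge q^{10}/\varrho$ and a forcing perturbation of $C^r$ size at most $\varrho/2$ after which every $K^{-10}$-critical letter is $K$-regular.*

*Proof.* On each column, the equation $(G+\tau)^n_\theta(a_i)=b_j$ defines a smooth function $\tau=E_{ij}(\theta)$. By (1), $E_{ij}'=-S/\sum_{l=1}^np_l$, so $|E_{ij}'|\le C$. By monotonicity, adding $\psi$ changes $E_{ij}$ by at most $\|\psi\|_\infty$.

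**The column ends.** At the column ends these functions take only $O(q)$ values in $[-1,1]$. After adding a constant of size at most $\varrho/4$ to $G$, all these values are at distance at least $\varrho q^{-2}$ from zero.

Put $h=\varrho q^{-3}$. No letter within $h$ of a column end is $h$-critical, even after adding a forcing of size $h$. So we need only consider columns of width at least $2h$. Along their letters the base points are $2h$-separated.

**Exact crossings.** Let $\psi$ be random forcing with mesh in $[h/2,h]$ and amplitude $s=h^{r+2}$. Put $K=s^{-3}$, and now define $E_{ij}$ using $G+\psi$. Call a solution of $E_{ij}(\theta)=\tau$ *bad* if $|E_{ij}'(\theta)|<2/K$, or if no $k$ gives both stability conditions for $G+\psi+\tau$ with constant $K/2$. We count $(i,j)$ modulo $(d,d)$. We claim
$$\frac1{4s}\int_{-2s}^{2s}\mathbb E\,\#\{\text{bad solutions}\}\,d\tau\le\frac{Cq^3}{s^2K}.\tag{8}$$

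Fix $\theta,i,j$ and put $v_l=\psi(\theta+(l-1)\omega)+\tau$. For fixed $\tau$, these variables are independent, with densities at most $1/s$. Let $\pi_\tau$ be their joint density.

Along the forward orbit $x$ of a given point, $p_l/p_{l'}=\partial x_{l'}/\partial v_l$ for $1\le l\le l'$. The point $x_{l'}$ moves by at most 1 as $v_l$ ranges over its support. Hence $\mathbb E(p_l/p_{l'})\le1/s$. The backward estimate is the same. So for each $k$, the stability conditions fail with probability at most $Cq^2/(sK)$. These conditions do not involve $v_k$.

Let $\Sigma\subset\mathbb R^n$ be the hypersurface of translations $v$ for which $a_i$ is sent into $b_j+\mathbb Z$. Its unit normal $\nu$ has positive coordinates. Put
$$\Phi(v)=2/K+C\,\mathbf 1_{\{\text{stability fails for every }k\}}.$$
Then $|E'|\le\Phi$ at a bad solution. By the area formula in $\theta$, the integral in (8) is bounded by the $\theta$-integral of a bounded number of expressions
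$$\mathbb E\sum_{|\tau|\le2s:\ v\in\Sigma}\Phi(v)=\int_{-2s}^{2s}\sum_{k=1}^n\int_\Sigma\Phi\,\pi_\tau\,\nu_k\,d\mathrm{vol}\,d\tau .$$
The equality is the change of variables $(v,\tau)\mapsto v-\tau(1,\dots,1)$, whose Jacobian is $\sum\nu_k$.

The measure $\nu_k\,d\mathrm{vol}$ projects to Lebesgue measure in the coordinates other than $v_k$. Given those coordinates, at most one $v_k$ in the support gives a point of $\Sigma$. So the $k$th inner integral is at most $s^{-1}\big(2/K+Cq^2/(sK)\big)$. This proves (8).

**Approximate crossings.** Put $\eta=K^{-10}$. The right side of (8) tends to zero. So there are $\psi$ and $|\tau|\le s$ with no bad solution at either level $\tau\pm\eta$. Replace $G$ by $G+\psi+\tau$, so that these levels become $\pm\eta$.

Suppose $|E_{ij}(\theta)|\le\eta$. Let $\theta'\ge\theta$ be the first point with $|E_{ij}(\theta')|=\eta$. It exists because the column ends are not critical. This solution is not bad. So it has a stable splitting time $k$, and
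$$|\partial_\theta\Delta|=|S|/p_k\ge|E_{ij}'|\ge2/K.$$
By (P), on $[\theta,\theta']\cap[\theta'-K^{-4},\theta']$ the unshifted map is $K$-stable on both sides of $k$, with $|\partial_\theta\Delta|\ge1/K$. There $\Delta$ vanishes after a shift of size at most $\eta$, so $|\Delta|\le K^{-8}$. This interval therefore has length at most $2K^{-7}$. Hence it contains $\theta$, and the letter at $\theta$ is regular. ∎

## 5. Proof of Proposition B

Apply Lemma 4.2 to the buffers and call the new map $G$. Put $\eta=K^{-10}$. Along a subsequence, one of the following cases always occurs.

**Case 1: no letter is $\eta$-critical.** Suppose a letter of $G+\tau$, with $|\tau|\le\eta/2$, has an orbit from $A_i$ to $R_j$. By (3), this orbit is within $\varepsilon$ of the orbit of $a_i$ at time $m_+$. It is within $\varepsilon$ of the backward orbit of $b_j$ at time $n-m_-$. By monotonicity, the shifts $\tau\pm3\varepsilon$ send $a_i$ to opposite sides of $b_j$. The letter is then $\eta$-critical, a contradiction.

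So all letters of these maps are trapping. Apply Lemma 4.1 with $\delta=\eta/2$. By unique ergodicity, the proportion of letters that are not good in a sufficiently long word is at most $q^{-100}$. Each such letter and its inverse have derivative at most $e^{Cq}$. Hence all sufficiently long words are good, and Lemma 2.2 gives hyperbolicity.

**Case 2: some letter is critical, hence regular.** By (P), we can move its base point by at most $2K^{-7}$ so that $\Delta=0$. Renumber the points so that $X_0=Y_0$.

Put $\delta=K^{-4}/10$ and $\delta_1=\delta^{r+2}$. A cutoff of width $\delta$ in $\theta$ lets us modify a single step of this letter. Modifications of amplitude $O(\delta_1)$ have $C^r$ size $O(\delta^2)$, so (P) applies. We claim that such modifications can achieve
$$\operatorname{dist}\big([X_i,X_{i+1}],\{Y_j\}_{j\in\mathbb Z}\big)\ge\delta_1^5\quad\text{for some }i.\tag{9}$$

If some gap $X_{i+1}-X_i$ is at most $\delta_1$, a translation at step $k$ suffices. Otherwise $\delta_1\le X_1-X_0\le1-\delta_1$, because $d\ge2$. Compose step $k$ with
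$$x\mapsto x+u\sin2\pi\big(x-\tfrac12(X_0+X_1)\big),\qquad|u|\le\delta_1.\tag{10}$$
The new difference $X_1-X_0$ sweeps an interval of length at least $\delta_1^2$. Choose $u$ so that it is at distance at least $\delta_1^4$ from every $Y_j-Y_0$.

Now consider two further translations at step $k$. The first makes $X_0-Y_0\in(0,\delta_1^4/2)$, and the second makes $X_0-Y_0\in(-\delta_1^4/2,0)$. Choose both so that every $X_i$ is at distance at least $\delta_1^5$ from every $Y_j$.

Between these translations, $X_0$ crosses $Y_0$ while $X_1$ crosses no $Y_j$. So for one of them, $[X_0,X_1]$ does not contain exactly one $Y_j$. Each period has $d$ gaps and $d$ points $Y_j$, so some gap is empty. This proves (9).

By (P), this gap stays empty for $\theta$ in an interval $T$ of length $\delta_1^6$ and for all maps $2\delta_1^6$-close to the modified one. A good letter over $T$ therefore sends $A_i$ and $A_{i+1}$ into the same lifted component of $A$. It sends $R_i$ there as well.

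Apply Lemma 4.1 with $\delta_1^6$ in place of $\delta$, and choose $J'\subset T$ as in (b). Transfer the arc $R_i$ from $R$ to $A$. This gives a partition $(A',R')$ of order $d-1$.

For $\theta\in\bar J'$, the first $J$-letter sends $A'$ into $A$, and all $J$-letters within time $\pm m$ are good. So (3) holds for $(A',R')$ at scale $Q$, with radius $w$ and $\varepsilon=e^{Cq}2^{-m/2q}$. The radius is polynomial in $Q$, and $\varepsilon$ is negligible in $Q$. ∎

## 6. Signed crossings

From now on $d=1$. We also regard $A$ and $R$ as intervals of the line, with $R$ between $A$ and $A+1$. Their midpoints are $a<b$.

The *index* of a trapping word $W$ is the integer $\iota$ with $W(A)\subset A+\iota$. It is additive under composition and constant in continuous families of trapping words.

### 6.1 Signs

Label the points of $A+\mathbb Z$ by $e=+1$ and those of $R+\mathbb Z$ by $e=-1$. Common endpoints may carry either label. Fix $1\le L\le e^{Cq}$.

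A word of length $n$ *has sign* $\sigma\in\{\pm1\}$ if every orbit, with any allowed labels at its ends, satisfies
$$\sigma S\ge L(e_0p_0-e_np_n)+p_0+p_n.\tag{11}$$
A word is *neutral* if it is good and has both signs.

The inequalities (11) telescope. A composition of words of sign $\sigma$ therefore has sign $\sigma$, with an extra term $2p_j$ on the right for each junction time $j$.

**Lemma 6.1.** *Let $W_t=G^n_t$, for $t$ in an interval, be composed of letters of sign $\sigma$. Suppose its first and last $\nu$ letters are neutral. Then for each integer $k$, the set*
$$\{t:W_t(A)\cap(R+k)\ne\emptyset\}$$
*has diameter at most $2^{1-\nu}$. Moreover, $\sigma\partial_tW_t(x)>0$ whenever $x\in A$ and $W_t(x)\in R+k$.*

*Proof.* Along an orbit from $A$ to $R+k$, the quantity $\sigma S$ dominates the weight at every cut time. Hence $\sigma S\ge2^\nu\max(p_0,p_n)$, that is,
$$\sigma\partial_tW\ge2^\nu\max(1,\partial_xW).$$
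Suppose $W_t(x)=y$ had two solutions with $(x,y)\in A\times(R+k)$ whose $t$-coordinates differ by more than $2^{1-\nu}$. Along the segment joining them, oriented by increasing $t$, the function $\sigma(W_t(x)-y)$ would have positive derivative at every zero. It cannot then have two zeros. ∎

**Lemma 6.2.** *Take a trapping word of length at most $\lambda$, where $\lambda\ge q$. If it is preceded and followed by at least $C\lambda$ neutral letters, with $C$ large, then the whole word is neutral.*

*Proof.* Let there be at least $\nu$ neutral letters on each side. Goodness is immediate. Every orbit enters the middle word in $R$ or leaves it in $A$. So its weights in the middle word are at most $e^{O(\lambda)}2^{-\nu}\max(p_0,p_n)$. A bound of the same form holds for the amount by which the middle word can violate (11).

The first and last junctions contribute an extra $e^{-O(q)}(p_0+p_n)$. For $\nu\ge C\lambda$ this compensates for the loss. ∎

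### 6.2 Configurations

Let $\Omega$ be a nonempty compact metric space, and let $D_1,\dots,D_N$ be compact intervals. A continuous map $c:\Omega\to\prod D_i$ is *essential* if every continuous $\varphi:\Omega\to\mathbb R^N$ satisfying
$$\varphi_i>0\text{ on }\{c_i=\min D_i\},\qquad\varphi_i<0\text{ on }\{c_i=\max D_i\}$$
has a zero. The Poincaré–Miranda theorem says that the identity map of a box is essential.

**Lemma 6.3.** *Let $c$ be essential, let $c':\Omega\to\mathbb R^N$ be continuous, and let $D_i'$ be nondegenerate compact intervals. Suppose $c_i'<\min D_i'$ on $\{c_i=\min D_i\}$ and $c_i'>\max D_i'$ on $\{c_i=\max D_i\}$. Then the restriction of $c'$ to $\Omega'=c'^{-1}(\prod D_i')$ is essential.*

*Proof.* Given $\varphi$ on $\Omega'$, use Tietze's theorem to extend each $\varphi_i$ to $\Omega$, positively on $\{c_i'\le\min D_i'\}$ and negatively on $\{c_i'\ge\max D_i'\}$. The extension has a zero, which must lie in $\Omega'$. ∎

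In particular, an essential map stays essential over any smaller box in the interior.

We say that $F$ *has configurations* if, for some fixed $\gamma\ge10$ and infinitely many $q$, there are:

- a $q$-base $J$, a number $1\le L\le e^{Cq}$, and a negligible $w$;
- signs $\sigma_1,\dots,\sigma_N$ with $N\le q^\gamma$ and $\sum\sigma_i=0$;
- intervals $D_i$ of length at least $q^{-\gamma}$, each inside a column and at distance at least $q^{-\gamma}$ from its ends;
- a continuous family $(G_s)_{s\in\Omega}$, tending uniformly to $F$ in $C^r$, and an essential map $c:\Omega\to\prod D_i$.

Writing $I_i(s)=[c_i(s)-w,c_i(s)+w]$, we require the following of the letters of $G_s$.

**(C1)** A letter starting at $\theta\notin\bigcup I_i(s)$ is neutral. Its index is $\iota+\sum_{c_i(s)<\theta}\sigma_i$, where $\iota$ depends only on the column.

**(C2)** A letter starting in $I_i(s)$ and in no other $I_j(s)$ has sign $\sigma_i$.

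### 6.3 Existence

**Proposition 6.4.** *If $F$ has buffers of order 1, then it has configurations.*

*Proof.* Apply Lemma 4.1 and choose $J'\subset J$ as in (b). Then apply Lemma 4.2 to $J'$ at scale $Q$, with $w$ in place of $\varrho$. Call the resulting map $G$. The constant $K$ is polynomial in $Q$, and Lemma 4.1(a) holds for all maps $K^{-4}$-close to $G$. We construct a configuration at scale $Q$. Put
$$\ell_1=Qq^{-6\gamma},\qquad\vartheta=\exp(-Qq^{-7\gamma}).$$
Note that $e^{Cq}\vartheta$ is negligible in $Q$.

**Step 1: runs.** Divide a $J'$-letter, of length $n\le2Q$, into $J$-letters. Outside at most $5q^\gamma$ time intervals of length at most $\ell$, it consists of *stretches* of good $J$-letters. The first and last stretches have length at least $m-2q$.

An *$A$-run* of an orbit is a word within a stretch at all of whose cut times the orbit is in $A$ modulo 1. Define $R$-runs likewise. Each stretch consists of an $R$-run, at most one further letter, and an $A$-run; either run may be empty. Weights at least double across each letter of an $A$-run, and at least halve across each letter of an $R$-run.

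Consequently, if $[i,j]$ contains no $R$-run longer than $\lambda\ge\ell$, then
$$p_i/p_j\le\exp(Cq^\gamma\lambda)\,2^{-(j-i)/2q}.\tag{12}$$
If it contains no $A$-run longer than $\lambda$, the same bound holds for $p_j/p_i$.

Put $K_1=\exp(CQq^{-5\gamma})$. Call a time interval *rising* if $p_i/p_j\le K_12^{-(j-i)/2q}$ for all $i\le j$ in it. Call it *falling* if this holds for $p_j/p_i$.

**Step 2: merging.** Suppose the orbit $x$ of $a$ has no $R$-run longer than $\ell$ in $[0,k]$. Let $z$ be any orbit. If $z$ has no $A$-run longer than $3\ell_1$ in $[0,k]$, then $[0,k]$ is falling for $z$.

Otherwise, let $j_0$ be the first cut time at least $2\ell_1$ after the start of its first such run. Then $[0,j_0]$ is falling and $k-j_0\ge\ell_1/2$. Both $x$ and $z$ are in $A$-runs during $[j_0-\ell_1,j_0]$. So at time $j_0$ they are within $2^{-\ell_1/2q}\le\vartheta^{10}$ of each other, modulo 1.

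By (12), $x$ is $\vartheta^{-1}$-stable on $[0,k]$. By Lemma 2.1, on $[j_0,k]$ the two orbits differ by $O(\vartheta^2)$, and their weight ratios agree up to factors $1+O(\vartheta^2)$. In particular, $[j_0,k]$ is rising for $z$ and $p_{j_0}\le\vartheta p_k$. We say that $z$ *merges* with $x$.

If $z_0\in A$ and $z$ merges, then its first long $A$-run starts at time 0. In that case also $p_0\le\vartheta p_k$.

**Step 3: valleys.** Call an orbit a *valley* if $[0,n]$ is a union of at most three consecutive intervals, with the falling ones first and the rising ones last. Put $P=\max(p_0,p_n)$. For a valley,
$$p_j\le K_1^2\,2^{-m/4q}P\le\vartheta P\qquad(m/2\le j\le n-m/2).$$
For any orbit and any cut time $j'$ in the first stretch, summing geometric series gives
$$\sum_{j\le j'}p_j\le e^{Cq}(p_0+p_{j'}).\tag{13}$$
The last stretch is symmetric. Hence a valley satisfies $|S|\le e^{Cq}P$.

If a valley starts in $A$, its weights at cut times increase through the first stretch, so $p_0\le\vartheta p_n$. If it ends in $R$, then $p_n\le\vartheta p_0$. It cannot do both, and in all cases $e_np_n-e_0p_0\ge P/2$.

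Choose $L=e^{C'q}$ with $C'$ large. Then valleys satisfy (11) for both signs. A $J'$-letter all of whose orbits are valleys is neutral.

**Step 4: letters that are not critical are neutral.** Let $\eta=K^{-10}$. Suppose the orbit $x$ of $a$ has an $R$-run longer than $\ell$. Split this run into two halves $H_1,H_2$, and normalize lifts so that they have index 0 and $x$ lies in $R$. Both $H_1^{-1}(R)$ and $H_2(A)$ are shorter than $\eta$.

Let $x^\pm$ be the orbits of $a$ under $G\pm\eta$. At the start of the run, $x^+\ge x+\eta$ and $x^-\le x-\eta$. After the first half, $x^+\ge\min A+1$ and $x^-\le\max A$. After the second half,
$$x^+-x^-\ge1+\eta-|H_2(A)|\ge1.$$
This inequality persists until time $n$, so the letter is $\eta$-critical.

For a letter that is not $\eta$-critical, Step 2 therefore applies with $k=n$. All its orbits are valleys, and it is neutral.

**Step 5: letters near a crossing.** Let $\theta_1,\dots,\theta_N$ be the base points of the $J'$-letters that send $a$ into $b+\mathbb Z$. These letters are regular. By (P), the $\theta_i$ are $K^{-4}$-separated, and every $\eta$-critical letter starts within $2K^{-7}$ of one of them. Let $k_i$ be the splitting time at $\theta_i$, and let $\sigma_i$ be the sign of $\partial_\theta\Delta$ there.

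Put $\delta=K^{-4}/10$. Let $\psi_i$ be a standard bump function supported within $\delta$ of $\theta_i+(k_i-1)\omega$ and equal to 1 within $\delta/2$. Define
$$G_s=G+\sum s_i\psi_i,\qquad|s_i|\le\delta^{r+2}.$$
The supports are disjoint, so the perturbation has $C^r$ size $O(\delta^2)$. The term $s_i\psi_i$ affects only step $k_i$ of the letters within $\delta$ of $\theta_i$.

For these letters, $\sigma_i\partial_\theta\Delta\ge1/2K$, and near $\theta_i$ the perturbation adds exactly $s_i$ to $\Delta$. So the zero $c_i(s)$ of $\Delta$ is a strictly monotone function of $s_i$ alone. Its range $D_i$ has polynomial length. The map $c$ is essential by Poincaré–Miranda.

Consider one of these letters, and write $k=k_i$. By $2K$-stability, the orbit of $a$ has no $R$-run longer than $\ell$ in $[0,k]$. Likewise, the backward orbit of $b$ has no $A$-run longer than $\ell$ in $[k,n]$. Apply Step 2 on both sides of $k$. Every orbit is either a valley or merges with both reference orbits, at times $j_0<k<j_1$.

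In the second case $|\Delta|\le\vartheta$. By (1) and (12), the terms of $S$ with $j_0<j\le j_1$ add up to $p_k(\partial_\theta\Delta+O(\vartheta))$. By (13) and the fact that $[0,j_0]$ is falling, the earlier terms contribute at most $e^{Cq}(p_0+p_{j_0})$. The later terms are symmetric. Therefore
$$\sigma_iS\ge\frac{p_k}{4K}-e^{Cq}(p_0+p_n).$$
If $e_0=+1$, then $p_0\le\vartheta p_k$, so $p_k/4K$ absorbs all terms involving $p_0$. If $e_0=-1$, the term $-Lp_0$ in (11) absorbs them. The other end is symmetric. So (11) holds with sign $\sigma_i$.

If $|\theta-c_i(s)|>w':=2K\vartheta$, then $|\Delta|>\vartheta$ and only valleys occur. The letter is then neutral. As $\theta$ passes $c_i(s)$, the image of $a$ crosses $b+\mathbb Z$ once, in direction $\sigma_i$. The letters at the column ends do not depend on $s$. This proves (C1) and (C2), with width $w'$.

**Step 6: the signs add up to zero.** Let $\iota_1,\iota_2$ be the indices at the left and right ends of the left column. Let $\iota_3,\iota_4$ be those of the right column.

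Start at the common endpoint $\theta_*$ of the columns. The left letter there leads to the right end of $J'$, and the right letter leads to the left end. So $G^{2Q+Q^-}_{\theta_*}$ is a composition of two letters in two ways. Comparing indices gives $\iota_2+\iota_4=\iota_3+\iota_1$. Hence
$$\sum\sigma_i=(\iota_2-\iota_1)+(\iota_4-\iota_3)=0.\qquad∎$$

## 7. Cancelling the crossings

Take configurations at scales $q$, and define $Q,m,\ell,\beta$ by (7). Let $J'$ be the $Q$-base with the same left endpoint as $J$. Let $J^*$ be the set of points of $J'$ at distance at least $\beta/10$ from its ends.

For $2q\le n\le Q-2q$, the floor $J'+n\omega$ contains no endpoint of $J$ in its interior. So when we divide the $J'$-letter at $t$ into $J$-letters, the cut times in this range are independent of $t$. At column ends we use the limiting division.

### 7.1 Confining each crossing to a time window

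**Lemma 7.1.** *Let $n_1,\dots,n_N\in[m,Q-m]$ be pairwise at least $10\ell$ apart, with $J'+n_i\omega$ in the middle third of $D_i$. There are compact intervals $E_i\subset\operatorname{int}D_i$ and time windows, containing $n_i$ and contained in $[n_i-2\ell,n_i+2\ell]$, with the following properties.*

*Let $c(s)\in\prod E_i$ and $t\in\bar J'$. Let $P^i_t$ be the word in the $i$th window of the $J'$-letter at $t$, minus a suitable integer independent of $s,t$.*

*(a) The $J$-letters outside the windows are neutral, with indices independent of $s$.*

*(b) All letters of $P^i_t$ have sign $\sigma_i$. At least the first and last $\ell/10q$ are neutral.*

*(c) For $t\in J^*$, $x\in A$ and $y\in R$, the number $\sigma_i(P^i_t(x)-y)$ is positive if $c_i(s)=\min E_i$ and negative if $c_i(s)=\max E_i$.*

*(d) If $P^i_t(A)$ meets $R$ for some $t\in J^*$, then $P^i_{t'}(A)$ meets no other translate of $R$, for any $t'\in\bar J'$.*

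*Proof.* **Case $\beta\ge\sqrt w$.** Let $E_i$ be the floor $J'+n_i\omega$ with pieces of length $\beta/20$ removed from both ends. Since $w=o(\beta)$, the interval $I_i(s)$ lies inside this floor. So it can be visited only at time $n_i$. End the window at cut times whose distances from $n_i$ lie in $[\ell,\ell+2q]$.

Then (a) and (b) hold. By (C1), we can normalize the indices on the two sides of $I_i(s)$ to be 0 and 1, in the order given by $\sigma_i$. This gives (c). By Lemma 6.1, the curves $t\mapsto P^i_t(x)$, $x\in A$, cross translates of $R$ in one direction only. This gives (d).

**Case $\beta<\sqrt w$.** Now $1/Q$ is negligible in $q$, while $Q^-$ is polynomial in $q$. Put $M=\lfloor\ell/Q^-\rfloor$. The floors
$$J'+(n_i+jQ^-)\omega,\qquad|j|\le M+1,$$
are adjacent and fill an interval $\hat E_i\subset D_i$. These intervals are pairwise disjoint. Let $E_i$ be the concentric interval of length $M\beta$. This length is polynomial in $q$, so $w=o(M\beta)$. The window $[n_i-MQ^-,\,n_i+(M+1)Q^-]$ satisfies (a) and (b).

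Assume $\sigma_i=+1$; the other sign is symmetric. With $\theta=t+n_i\omega$, the word $P_t=P^i_t$ is a composition of the *blocks* $G^{Q^-}_{\theta+j\beta}$, $|j|\le M$. They occur in increasing or decreasing order of $j$.

Only the first letter of a block can start in any of the intervals $I_j(s)$. By (C1), we can subtract an integer independent of $s$ so that blocks to the left of $I_i(s)$ have index 0 and those to the right have index 1. By one-directional crossing, blocks starting in $I_i(s)$ send $A$ into $A\cup R\cup(A+1)$.

If $c_i(s)=\min E_i$, then $3M/2-o(M)$ blocks start to the right of $I_i(s)$. So $P_t(A)$ lies above $R+M$. If $c_i(s)=\max E_i$, all but $M/2+o(M)$ blocks start to its left. So $P_t(A)$ lies below $R+M$. Subtracting $M$ gives (c).

For (d), work before this last subtraction. Let $P^\circ_t$ be the composition of the blocks with $|j|\le M-1$, defined for $t$ within $\beta$ of $J'$. The word $P_t$ is obtained from each of $P^\circ_{t-\beta}$, $P^\circ_t$, $P^\circ_{t+\beta}$ by adding two good blocks at the ends. Their total indices are $2,1,0$ respectively.

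Suppose $P_t(A)$ meets $R+M$ and $P_{t'}(A)$ meets $R+M\pm1$. Then both $P^\circ_t(A)$ and $P^\circ_{t'\mp\beta}(A)$ meet $R+M-1$. By Lemma 6.1, $|t-(t'\mp\beta)|$ is negligible in $Q$. This is impossible for $t\in J^*$ and $t'\in\bar J'$. More distant translates are then excluded by continuity in $t'$. ∎

### 7.2 Moving the crossings freely

**Lemma 7.2.** *If $F$ has configurations, then it has configurations in which all the $D_i$ are equal.*

*Proof.* The middle third of $D_i$ contains at least $Qq^{-\gamma}/4$ floors, whereas $Nm\le Qq^{-2\gamma}$. So we can choose the $n_i$ in Lemma 7.1 pairwise at least $m$ apart. Restrict $\Omega$ to $c^{-1}(\prod E_i)$, using Lemma 6.3.

By Lemma 6.1, the function $t\mapsto\sigma_i(P^i_t(a)-b)$ has at most one zero in $J^*$, with positive derivative there. Let $c_i'(s)$ be this zero. If the function is positive throughout, put $c_i'(s)=\min J^*$. If it is negative throughout, put $c_i'(s)=\max J^*$. Then $c'$ is continuous.

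Let $D'\subset\operatorname{int}J^*$ be the middle third of the wider column of $J'$. By (c) and Lemma 6.3, $c'$ is essential on $\Omega'=c'^{-1}((D')^N)$.

Put $w'=2^{1-\ell/10q}$, which is negligible in $Q$, and let $s\in\Omega'$. By Lemma 6.1 and (d), $P^i_t$ is trapping for $|t-c_i'(s)|>w'$. Its indices on the two sides are 0 and 1, in the order given by $\sigma_i$.

By Lemma 6.2, such a word becomes neutral when we include the letters within time $m/3$ on either side. These enlarged windows are disjoint. Together with (a) and (b), this gives (C1) and (C2) at scale $Q$, with the same signs and the same $L$. ∎

### 7.3 Cancellation

**Lemma 7.3.** *In a configuration at a sufficiently large scale with all $D_i$ equal, some $G_s$ is hyperbolic.*

*Proof.* If $N=0$, apply Lemma 2.2. Otherwise, match each positive sign with a negative one.

**Choice of times.** Call $n\in[0,Q)$ available if $J'+n\omega$ lies in the middle third of the common interval. Available times have density at least $q^{-\gamma}/4$. Divide $[0,Q)$ into segments of length about $Qq^{-4\gamma}$. A proportion at least $q^{-\gamma}/10$ of these segments contain available times with density at least $q^{-\gamma}/10$.

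Choose $N/2$ such segments, at distance at least $m$ from each other and from $0$ and $Q$. In each, choose two available times at least $Qq^{-6\gamma}$ apart. Assign the earlier to the positive member of a pair and the later to the negative member. Apply Lemma 7.1.

For one pair, write $U$ and $V$ for the positive and negative windows. Let $H$ be the word between them. Its length $n$ satisfies
$$Qq^{-6\gamma}/2\le n\le2Qq^{-4\gamma}.$$
Let $H_0$ and $H_3$ be the words of length $mq^{-2}+O(q)$ just before $U$ and just after $V$. The words $H_0,H,H_3$ consist of neutral letters. Normalize their indices to zero. All these words depend on $t\in\bar J'$ and on $s$. We will choose $s$ so that
$$W=H_3\,V\,H\,U\,H_0$$
is trapping for every $t$.

**Choice of the parameter.** Put
$$a_0=H_0(a),\quad a_1=H(a)\ \in A,\qquad b_1=H^{-1}(b),\quad b_2=H_3^{-1}(b)\ \in R.$$
Let $t_*$ be the midpoint of $J'$. By (c) and essentiality, there is $s$ with $c(s)\in\prod E_i$ such that, simultaneously for all pairs,
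$$U(a_0)=b_1,\qquad V(a_1)=b_2\qquad\text{at }t=t_*.\tag{14}$$
Fix this $s$. Put $\nu=\lfloor n/4q\rfloor$, and note that $\nu/\ell\to\infty$.

**Phases with $|t-t_*|>2^{1-\nu}$.** Split $H=H_2H_1$ into two parts of at least $\nu$ letters each. By (14), at $t_*$ both $H_1UH_0$ and $H_3VH_2$ have an orbit from $A$ to $R$. By Lemma 6.1, neither has one at $t$. By (d), neither has an orbit from $A$ to another translate of $R$. So both are trapping, and so is $W$.

**Phases with $|t-t_*|\le2^{1-\nu}$.** Put
$$v=U(a_0),\qquad u=H(v),\qquad y=V^{-1}(b_2).$$
Apply Lemma 6.1 to $HUH_0$ and to $H_3VH$. Together with (14), it shows that both $v-b_1$ and $y-a_1$ have the sign of $t-t_*$.

The $t$-derivatives of $a_0,a_1,b_1,b_2$ are at most $e^{Cq}$, by contraction. So those of $v$ and $y$ are at most $e^{C\ell}$. Hence $v-b_1$ and $y-a_1$ are $O(e^{C\ell}2^{-\nu})=o(1)$.

For $t\ge t_*$ we therefore have $b_1\le v\le a+1-c$. It follows that
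$$b\le u\le a_1+1-e^{-Cn},\qquad a_1\le y\le b-c .$$
For $t\le t_*$ we have $a+c\le v\le b_1$. It follows that
$$a_1+e^{-Cn}\le u\le b,\qquad b-1+c\le y\le a_1.$$
In both cases,
$$y+e^{-Cn}\le u\le y+1-e^{-Cn}.\tag{15}$$

The interval $HUH_0(A)$ contains $u$, and the interval $(H_3V)^{-1}(R)$ contains $y$. Both have length at most $\exp(Cn-cmq^{-3})$. This is $o(e^{-Cn})$, because $n=o(mq^{-3})$. By (15) the two intervals are disjoint modulo 1. So $W$ is trapping.

**Conclusion.** Each word $W$ has length at most $3mq^{-2}$. It is preceded and followed by neutral letters for time $m/3$, and these extensions are disjoint for different pairs. By Lemma 6.2, the extended words are neutral. Hence every $J'$-letter is good, and Lemma 2.2 applies. ∎

Proposition 6.4 and Lemmas 7.2 and 7.3 prove Proposition C.

## 8. Proofs of the theorems

*Proof of Theorem 1.* Openness is Lemma 2.2. Smooth maps with some fibre map that is not a translation are dense. Fix such a map and a finite $r\ge2$. Proposition A gives an arbitrarily close map with buffers. Finitely many applications of Proposition B, followed if necessary by Proposition C, show that this map is a $C^r$ limit of smooth hyperbolic maps. Since $r$ is arbitrary, the cases $r=1$ and $r=\infty$ follow.

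Mode-locking is open by monotonicity of $\rho$, and it is dense by Lemma 2.2. Finally, for a residual set of $F$, the map $F+\tau$ is hyperbolic for every rational $\tau$. This gives the devil's staircase. ∎

*Proof of Theorem 2.* Every perturbation above is a forcing perturbation, except (10). For Arnold maps we replace (10) by a translation by $u$, $|u|\le\delta_1$, at step $k-1$.

Here $k\ge2$. Indeed, if $k=1$, the orbit through $X_0=Y_0$ would satisfy $p_{m_+}/p_1\le2K$ by backward stability, contradicting (3).

Let $x_0,x_1$ be the positions at time $k-1$ of the orbits through $X_0,X_1$. After the translation,
$$X_1-X_0=x_1-x_0+\frac\alpha\pi\,\sin\pi(x_1-x_0)\,\cos\pi(x_0+x_1+2u).$$
The amplitude of this sinusoid is at least $c\delta_1$. So $X_1-X_0$ sweeps an interval of length at least $c\delta_1^3$. This is much larger than $\delta_1^4$, which is all that Section 5 needs. The first claim follows.

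For the second, intersect the resulting open dense sets of $g$ over all rational $(\tau,\alpha,\lambda)$ with $0<\alpha<1$ and $\lambda\ne0$. ∎

*Proof of Theorem 3.* Parametrize the projective line by angle divided by $\pi$. A cocycle homotopic to a constant then defines an element of $\mathcal F^r$. Forcing perturbations correspond to multiplication by rotations. After a first perturbation, the cocycle is smooth and not rotation-valued, so Proposition A applies.

A projective map of large norm expands only on one short arc. Hence there is only one repeller in Lemma 3.3, and the buffers have order 1. Proposition C uses only forcing perturbations. A hyperbolic projective action has uniform exponential growth of norms, so the cocycle is uniformly hyperbolic.

For the spectral statement we use the projection theorem of [ABD]. It implies that if a $C^r$ Schrödinger cocycle over an irrational rotation, with trace not identically zero, is a $C^r$ limit of uniformly hyperbolic $SL(2,\mathbb R)$ cocycles, then it is a $C^r$ limit of uniformly hyperbolic Schrödinger cocycles. So for generic $V$, the cocycle is uniformly hyperbolic at every rational energy. Such energies lie outside the spectrum [Jo], which is therefore nowhere dense. The spectrum of an ergodic Schrödinger operator has no isolated points, so it is a Cantor set. ∎
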